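\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\As}{\mathcal{A}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ms}{\mathcal{M}}
\newcommand{\Gs}{\mathcal{G}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Vs}{\mathcal{V}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}

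\begin{document}
\title[The heat maximal operator and the Bakry--\'Emery curvature]{The heat maximal operator and\\ the Bakry--\'Emery curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Hs^*$ be the maximal operator of the heat semigroup of a complete weighted Riemannian manifold. In this paper, we determine to what extent the Bakry--\'Emery curvature governs the weak type $(1,1)$ of $\Hs^*$. If the $N$-dimensional curvature is nonnegative, the weak type constant is at most $C\log N$, and this order is attained on convex hypersurfaces. For $N=\infty$ no bound survives: $\Hs^*$ is not of weak type $(1,1)$ for a generic smooth uniformly convex potential on $\R^n$, $n\geq2$. The weak type is restored by an upper bound on the Hessian, and more generally by a Hardy inequality adapted to a family of admissible balls. This extends the theorems of Sj\"ogren and Salogni on the Gauss and inverse Gauss measures to operators without an explicit kernel, and to manifolds whose Ricci curvature is unbounded from below.
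\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a complete connected Riemannian manifold of dimension $n$, let $V$ be a smooth real function on $M$, and set $\dd\mu\coloneqq e^{-V}\,\dd\vol$. The weighted Laplacian
\[
\Ls f\coloneqq-\Delta f+\nabla V\cdot\nabla f,\qquad f\in C_c^\infty(M),
\]
is nonnegative and essentially self-adjoint on $L^2(\mu)$. Write $P_t\coloneqq e^{-t\Ls}$. In this paper, we study the weak type $(1,1)$ of the maximal operators
\[
\Hs^*_Tf\coloneqq\sup_{0<t<T}|P_tf|,\qquad \Hs^*\coloneqq\Hs^*_\infty,
\]
in terms of the Bakry--\'Emery curvature tensors
\[
\Ric_V\coloneqq\Ric+\nabla^2V,\qquad \Ric_V^N\coloneqq\Ric_V-\frac{\dd V\otimes\dd V}{N-n}\quad(n<N<\infty).
\]
When $V$ is constant we also allow $N=n$, with $\Ric_V^n\coloneqq\Ric$.

The operator $\Hs^*$ is always bounded on $L^p(\mu)$ for $p>1$~\cite{Stein}. By an example of Ornstein~\cite{Ornstein}, the abstract theory does not extend to $p=1$, so some geometry is needed there. The basic non-doubling cases are the two quadratic potentials on $\R^n$. For the Gauss measure, $V=|x|^2$, the weak type $(1,1)$ is due to Muckenhoupt~\cite{Muck} if $n=1$ and to Sj\"ogren~\cite{Sjogren} in general; see also~\cite{GMMST}. For the inverse Gauss measure, $V=-|x|^2$, it is due to Salogni~\cite{Salogni}. Bruno~\cite{Bruno} gave another proof of her theorem, and made it the basis of his weak type estimates for the imaginary powers and the Riesz transforms of the corresponding operator $\As=\Ls/2$. Linear potentials are treated in~\cite{LSW}, and further linear drifts and orthogonal expansions in~\cite{CCS,BCCS,Nowak}. These results rest on explicit formulas, or sharp estimates, for the heat kernel.

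\smallskip

In~\cite{Bruno}, $\As$ is proposed as a test case for two general problems. The first is whether a lower bound on $\Ric_V$, which by Bakry's theorem~\cite{Bakry} controls the Riesz transform for $1<p<\infty$, has any consequence at $p=1$. The second is whether there is an endpoint theory on manifolds with super-exponential volume growth and Ricci curvature unbounded from below. For the weak type $(1,1)$ of the Riesz transform both problems are now settled: the obstacle method of Ouyang, Spector and Stockdale~\cite{OSS} gives it on every complete manifold, whatever its curvature~\cite{CJLL,BHV}. For the maximal operator on the unweighted space $\R^n$, Spector and Stockdale~\cite{SS} recently lowered the weak type constant from $O(\sqrt n)$ to $O(\log n)$. As far as we know, it was not known whether $\Hs^*$ is of weak type $(1,1)$ for every convex potential, even on $\R^2$.

\bigskip

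We show that for the maximal operator the curvature does matter, and that the decisive parameter is $N$. We prove that
\begin{itemize}
\item \emph{if $\Ric_V^N\geq-\kappa$, the weak type $(1,1)$ constant of $\Hs^*_T$ is at most $C\log(N+\kappa T)$. This is sharp in both $N$ and $\kappa T$, already for unweighted manifolds};
\item \emph{if $n\geq2$ and $\kappa\in\R$, then for a generic smooth $V$ on $\R^n$ with $\nabla^2V\geq\kappa I$, none of the operators $\Hs^*_T$, $T>0$, is of weak type $(1,1)$};
\item \emph{if $\Ric$ is bounded from below and $\nabla^2V$ is bounded, then $\Hs^*_T$ is of weak type $(1,1)$ for every $T<\infty$. So is $\Hs^*$, if in addition $|\nabla V|$ tends to infinity}.
\end{itemize}
The precise statements are Theorems~\ref{teo:N}, \ref{teo:generic} and~\ref{teo:Hardy} and Corollary~\ref{cor:Hessian}. The following table collects their main cases.

\begin{table}[h]
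\renewcommand{\arraystretch}{1.35}
\centering
\begin{tabular}{|c|c|c|}
\hline
hypothesis & operator & weak type $(1,1)$ constant\\ \hline
$\Ric_V^N\geq0$ & $\Hs^*$ & $\approx\log N$ in the worst case\\ \hline
$\Ric_V^N\geq-\kappa$ & $\Hs^*_T$ & $\approx\log(N+\kappa T)$ in the worst case\\ \hline
$M=\R^n$, $n\geq2$, $\nabla^2V\geq\kappa I$ & $\Hs^*_T$ & infinite for generic $V$\\ \hline
$M=\R^n$, $\nabla^2V$ bounded & $\Hs^*_T$, $T<\infty$ & finite\\ \hline
$M=\R^n$, $0<\kappa I\leq\pm\nabla^2V\leq\kappa'I$ & $\Hs^*$ & finite\\ \hline
\end{tabular}
\end{table}

Thus the theorems of Sj\"ogren and Salogni are not consequences of a lower curvature bound, not even of a positive one in the flat plane. They do follow from two-sided bounds, with no use of Mehler's formula. The first result extends the bound of~\cite{SS} to all manifolds with nonnegative Ricci curvature, and shows that it cannot be improved for convex hypersurfaces. Any better bound on $\R^n$ must therefore use more than the sign of the curvature. The second result implies that almost everywhere convergence of the heat semigroup fails in $L^1$ for an infinite product of copies of a uniformly log-concave measure (Corollary~\ref{cor:product}). The general form of the third covers the warped product that motivates~\cite{Bruno} (Remark~\ref{rem:examples}).

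\smallskip

All the negative results come from one convex potential on $\R^2$. It vanishes on a long thin region and is very steep outside it. A unit of mass placed far away slides down and reaches the thin region at a time that we can prescribe. The boundary of the region is slightly curved, which contracts the noise collected on the way, so we can prescribe the point of arrival too. We let mass arrive at the point with binary digits $d_1,\dots,d_k$ at a time proportional to $\sum_jd_j4^{-j}$. At that moment a typical point receives equal contributions from about $k/2$ scales of earlier arrivals. Delaying mass by starting it far away is the device behind Ornstein's example and Tao's version of it for the free group~\cite{Tao}. Space-time sets of critical dimension and small capacity are familiar from parabolic potential theory~\cite{KW,TW}. The point here is that both can be produced by a convex potential.

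The upper bound $\log N$ uses no obstacle problem. We truncate the solution of the heat equation and compare its time averages at consecutive dyadic scales by means of a square function, in the spirit of energy estimates for parabolic capacity~\cite{Pierre}. The Li--Yau inequality limits the number of scales. For the third result, we dominate $\Hs^*$ by the ergodic maximal operator and a weighted Green operator. The weak type of the latter follows by combining the usual capacitary argument~\cite{Mazya} with Agmon's identity~\cite{Agmon}.

\subsection*{Structure of the paper and notation}
Section~\ref{sec:prel} contains the results that we quote and a comparison lemma. The model potential is constructed in Section~\ref{sec:model}. Section~\ref{sec:N} deals with finite $N$ and Section~\ref{sec:generic} with $N=\infty$. The positive results for non-doubling measures are in Section~\ref{sec:Hardy}, which does not depend on Sections~\ref{sec:model}--\ref{sec:generic} except for its last remark.

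\smallskip

Norms $\|\cdot\|_p$ refer to the measure $\mu$, and $\|\nabla^2V\|$ is the pointwise operator norm. The letters $c$ and $C$ stand for positive constants which may change from line to line. We write $a\lesssim b$ if $a\leq Cb$, and $a\approx b$ if also $b\lesssim a$. In Sections~\ref{sec:model} and~\ref{sec:N} all these constants are absolute.

\section{Preliminaries}\label{sec:prel}
For an open set $U\subseteq M$, let $P_t^U$ be the heat semigroup with Dirichlet conditions on $U$, and let $p_t^U(x,y)$ be its kernel with respect to $\mu$. This kernel is symmetric, smooth and nonnegative. It increases with $U$, and converges to $p_t\coloneqq p_t^M$ along any exhaustion of $M$; see~\cite{Grigoryan}. Moreover $p_t^U(x,\cdot)\,\dd\mu$ is the law at time $t$ of the diffusion with generator $-\Ls$, started at $x$ and killed on leaving $U$.

Denote by $\w_T(U)\in[1,\infty]$ the best constant in
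\[
\alpha\,\mu\Big\{x\in U\colon\sup_{0<t<T}|P_t^Uf(x)|>\alpha\Big\}\leq\w_T(U)\,\|f\|_1,\qquad f\in L^1(U,\mu),\ \alpha>0.
\]
If $U\subseteq\R^n$ has the Euclidean metric, we write $\w_T(U,V)$ to display the potential. By positivity and monotone convergence, it is enough to test this inequality on bounded $f\geq0$ with compact support and on finite sets of times. Likewise, $\w_T(U)$ increases with $T$ and $U$, and $\w_T(M)$ is the supremum of $\w_T(U)$ over relatively compact $U$. Adding a constant to $V$ does not change $\w_T$. Multiplying all distances by $\ell$ replaces $T$ with $\ell^2T$.

\subsection{Known estimates}
We use the following three facts.

\textbf{1.} By the Hopf--Dunford--Schwartz theorem~\cite[Section VIII.7]{DS}, the ergodic maximal operator
\[
\Ms f\coloneqq\sup_{s>0}\frac1s\int_0^sP_t|f|\,\dd t
\]
is of weak type $(1,1)$, with an absolute constant.

\textbf{2.} Let $u$ be a positive solution of $\partial_tu+\Ls u=0$ on $(0,\infty)\times M$, and let $\kappa\geq0$. The Li--Yau inequality (\cite{LY}; see~\cite{XDLi} for the weighted case) implies that
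\begin{align}
\partial_t\log u(t,x)&\geq-CN\,(t^{-1}+\kappa)&&\text{if $\Ric_V^N\geq-\kappa$ on $M$},\label{LYglobal}\\
\partial_t\log u(t,x)&\geq-C_N\,(t^{-1}+\kappa+r^{-2})&&\text{if $\Ric_V^N\geq-\kappa$ on $B(x,r)$}.\label{LYlocal}
\end{align}
Here $C$ is absolute and $C_N$ depends only on $N$.

\textbf{3.} If $\Ric_V\geq0$, then $2s|\nabla P_s\varphi|^2\leq P_s(\varphi^2)-(P_s\varphi)^2$ for bounded real $\varphi$~\cite[Theorem 4.7.2]{BGL}. Hence
\begin{equation}\label{TV}
\int_M|p_s(z,y)-p_s(z',y)|\,\dd\mu(y)\leq\frac{d(z,z')}{\sqrt{2s}}.
\end{equation}

\subsection{Changing the potential}
Set
\[
W_V\coloneqq\tfrac14|\nabla V|^2-\tfrac12\Delta V.
\]
Then $e^{-V/2}\Ls\,e^{V/2}=-\Delta+W_V$. In particular,
\begin{equation}\label{groundstate}
\int_MW_V\,\psi^2\,\dd\mu\leq\int_M|\nabla\psi|^2\,\dd\mu\qquad\text{for all real }\psi\in C_c^\infty(M).
\end{equation}

\begin{lemma}\label{lem:compare}
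Let $U\subset\R^n$ be open and bounded, let $V$ and $V'$ be smooth near $\overline U$, and let $T<\infty$. If $|V-V'|\leq\eta$ and $T|W_V-W_{V'}|\leq\eta$ on $U$, then
\[
\w_T(U,V')\geq e^{-4\eta}\,\w_T(U,V).
\]
\end{lemma}
\begin{proof}
We have $P_t^Uf=e^{V/2}e^{-t(-\Delta+W_V)}(e^{-V/2}f)$, with Dirichlet conditions on $U$. By the Feynman--Kac formula, for $f\geq0$ and $t<T$ the semigroup of $V'$ applied to $f$ is at least $e^{-2\eta}$ times that of $V$. The two measures differ by a factor between $e^{-\eta}$ and $e^{\eta}$.
\end{proof}

\section{A model potential}\label{sec:model}
In this section $k$ is a large integer, and
\[
\eps\coloneqq2^{-k},\qquad R\coloneqq\eps^{-1},\qquad D\coloneqq\{z=(x,y)\in\R^2\colon|z|<\eps^{-5}\}.
\]

\begin{proposition}\label{prop:model}
There are absolute constants $c$, $T_0$ and $k_0$ such that, for every $k\geq k_0$, there is a smooth convex function $G\geq0$ on $\R^2$ with the following properties:
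\begin{itemize}
\item[\emph{(1)}] $G(0)\leq\eps^{-5}$, $|\nabla G|\lesssim\eps^{-4}$ and $\|\nabla^2G\|\lesssim\eps^{-5}$;
\item[\emph{(2)}] $G=0$ on the set $\{x\leq0,\ R-10\eps+\eps x\leq y\leq R-\eps\}$;
\item[\emph{(3)}] $\w_{T_0}(D,G)\geq ck$.
\end{itemize}
\end{proposition}

\subsection{The construction}
Fix a smooth convex function $\sigma$ on $\R$ with $\sigma(s)=1/2$ for $s\leq0$ and $\sigma(s)=s$ for $s\geq1$. It is nondecreasing, and $\sigma(s)\geq s$ for all $s$. Put
\[
\chi(s)\coloneqq\eps\big(\sigma(s/\eps)-\tfrac12\big),\qquad\psi(x,y)\coloneqq\sqrt{\sigma(x)^2+\sigma(y)^2}.
\]
The function $\chi$ is convex and nondecreasing. It vanishes for $s\leq0$, equals $s-\eps/2$ for $s\geq\eps$, and is at least $(s-\eps)_+$. The function $\psi$ is smooth and convex, and its first and second derivatives are bounded. We define
\[
G(x,y)\coloneqq\eps^{-4}\Big[\chi\big(\psi(x,y)-R\big)+\chi\big(R-10\eps+\eps x-y\big)\Big].
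\]
Then $G$ is smooth, convex and nonnegative, and (1) holds. It vanishes where $\psi\leq R$ and $y\geq R-10\eps+\eps x$. This gives (2), because $\frac14+(R-\eps)^2\leq R^2$. For the rest of this section $\dd\mu=e^{-G}\,\dd z$. We need three more observations.

First, $9+(R-5\eps)^2\leq R^2$, so $G$ vanishes on the cells
\[
E_i\coloneqq[\,2+i\eps,\ 2+(i+1)\eps)\times[R-7\eps,\ R-5\eps],\qquad0\leq i<2^k.
\]
They are disjoint, and $\mu(E_i)=2\eps^2$.

Second, $\psi\geq y$, so that
\[
G\geq\eps^{-4}\big[(y-R-\eps)_++(R-11\eps+\eps x-y)_+\big].
\]
Hence $\int_\R e^{-G(x,y)}\,\dd y\lesssim\eps(1+|x|)$, and
\begin{equation}\label{volume}
\mu(B(z,s))\lesssim\eps s(1+s)\qquad\text{for }z\in\textstyle\bigcup_iE_i,\ s>0.
\end{equation}

Third, write $x=r\sin\theta$, $y=r\cos\theta$, and consider the truncated sector
\[
S\coloneqq\{r>R+\eps,\ \tfrac32\eps<\theta<\tfrac72\eps\}.
\]
In $S$ we have $x>1$, $y>1$ and $y-\eps x\geq R(1-\theta^2/2-\eps\theta)>R-10\eps$. Therefore
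\begin{equation}\label{radial}
G=\eps^{-4}(r-R-\eps/2)\qquad\text{in }S.
\end{equation}

\subsection{Two lemmata on the diffusion}
Let $X$ be the diffusion associated with $G$, that is, $\dd X_t=-\nabla G(X_t)\,\dd t+\sqrt2\,\dd B_t$ with $B$ a planar Brownian motion. The first lemma uses only the convexity of $G$.

\begin{lemma}\label{lem:near}
Suppose that $G(z)=0$ and $|z'-z|^2\leq t/2$, and let $U=B(z,8\sqrt t)$. Then
\[
p_t^U(z',z)\geq\frac1{4\mu(U)}.
\]
\end{lemma}
\begin{proof}
Let $s=t/2$. Since $z$ is a minimum point of $G$, we have $\nabla G(\zeta)\cdot(\zeta-z)\geq0$ for all $\zeta$. By It\^o's formula, $|X_a-z|^2+4(s-a)$ is then a nonnegative supermartingale for $0\leq a\leq s$. Starting from either $z$ or $z'$, the probability of leaving $U$ by time $s$ is thus at most $5s/(128s)<1/20$. With~\eqref{TV}, this gives
\[
\int_U\min\big(p_s^U(z,\cdot),p_s^U(z',\cdot)\big)\,\dd\mu\geq\int_{\R^2}\min\big(p_s(z,\cdot),p_s(z',\cdot)\big)\,\dd\mu-\frac1{10}\geq1-\frac1{2\sqrt2}-\frac1{10}>\frac12.
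\]
Now $p_t^U(z',z)=\int_Up_s^U(z',\cdot)\,p_s^U(z,\cdot)\,\dd\mu$ is at least the integral of the square of that minimum. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

The second lemma says that both the time and the place of arrival can be prescribed.

\begin{lemma}\label{lem:arrival}
Fix $T_0\geq2$, and let $k$ be large enough in terms of $T_0$. Let $1\leq t_*\leq T_0-1$ and $2\eps\leq\theta_*\leq3\eps$. Start $X$ at the point with $r=R+\eps+\eps^{-4}t_*$ and $\theta=\theta_*$, and let $\tau$ be its exit time from $S$. With probability at least $1/2$, the path stays in $D$ up to time $\tau$, and
\[
|\tau-t_*|\leq2\eps^3,\qquad r(X_\tau)=R+\eps,\qquad|\theta(X_\tau)-\theta_*|\leq\eps^2.
\]
\end{lemma}
\begin{proof}
By~\eqref{radial}, the polar coordinates of $X$ satisfy
\[
\dd r_t=(r_t^{-1}-\eps^{-4})\,\dd t+\sqrt2\,\dd\beta_t,\qquad\dd\theta_t=\sqrt2\,r_t^{-1}\,\dd\beta'_t\qquad(t\leq\tau),
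\]
where $\beta$ and $\beta'$ are one-dimensional Brownian motions. In $S$ we have $0<r^{-1}\leq\eps$ and
\[
-\Ls(r^{-1})=r^{-3}+\eps^{-4}r^{-2}\geq\eps^{-4}r^{-2}.
\]
By Dynkin's formula, $\E\int_0^\tau r_t^{-2}\,\dd t\leq\eps^5$. Doob's inequality now shows that, outside an event of probability at most $2\eps+2T_0\eps^2$,
\[
\sup_{t\leq\tau}|\theta_t-\theta_*|\leq\eps^2\qquad\text{and}\qquad\sup_{t\leq T_0}\sqrt2\,|\beta_t|\leq\eps^{-1}.
\]
Assume that both bounds hold. The first prevents the path from leaving $S$ through its straight sides. The second gives
\begin{equation}\label{ballistic}
\big|r_t-(R+\eps)-\eps^{-4}(t_*-t)\big|\leq T_0\eps+\eps^{-1}\leq2\eps^{-1}\qquad\text{for }t\leq\min(\tau,T_0).
\end{equation}
As $r_t\geq R+\eps$ for these $t$, we get $\min(\tau,T_0)\leq t_*+2\eps^3<T_0$. Thus $\tau<T_0$ and $r_\tau=R+\eps$. Taking $t=\tau$ in~\eqref{ballistic} yields $|\tau-t_*|\leq2\eps^3$. Finally,~\eqref{ballistic} implies $r_t<\eps^{-5}$ for $t\leq\tau$.
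\end{proof}

\subsection{Proof of Proposition~\ref{prop:model}, (3)}
Let $A\geq1$ be an absolute constant, chosen below, and let $T_0\coloneqq2+A$. For $0\leq i<2^k$ write $i\eps=\sum_{j=1}^kd_j(i)2^{-j}$ with $d_j(i)\in\{0,1\}$, and put
\[
t_i\coloneqq1+A\sum_{j=1}^kd_j(i)\,4^{-j},\qquad\theta_i\coloneqq(2+i\eps)\eps.
\]
Let $z_i$ be the starting point in Lemma~\ref{lem:arrival} for $t_*=t_i$ and $\theta_*=\theta_i$.

Fix $i$, a point $z\in E_i$, and an index $j$ with $d_j(i)=1$. Let $I_j$ be the set of all $m$ which have the same first $j-1$ digits as $i$ and satisfy $d_j(m)=0$. It has $2^{k-j}$ elements, and the sets $I_j$ are pairwise disjoint. For $m\in I_j$,
\[
|i-m|\eps\leq2^{1-j},\qquad\tfrac23A\,4^{-j}\leq t_i-t_m\leq\tfrac43A\,4^{-j}.
\]
Start $X$ at $z_m$, and consider the event $\Omega$ described in Lemma~\ref{lem:arrival}. On $\Omega$,
\[
X_\tau=(2+m\eps,\,R)+O(\eps),\qquad\text{while}\qquad z=(2+i\eps,\,R)+O(\eps),
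\]
with bounds independent of $A$. Hence $|X_\tau-z|\leq C_12^{-j}$ for an absolute constant $C_1\geq1$. We choose $A\coloneqq4C_1^2$. On $\Omega$ we then have
\[
\tfrac12A\,4^{-j}\leq t_i-\tau\leq2A\,4^{-j},\qquad|X_\tau-z|^2\leq\tfrac12(t_i-\tau).
\]
For large $k$, the disc $B(z,8\sqrt{t_i-\tau})$ is contained in $D$. By the strong Markov property, Lemma~\ref{lem:near} and~\eqref{volume},
\[
p_{t_i}^D(z_m,z)\geq\E\big[1_\Omega\,p^D_{t_i-\tau}(X_\tau,z)\big]\gtrsim2^j\eps^{-1}.
\]
Summing over $m\in I_j$ and over $j$, we obtain
\begin{equation}\label{allscales}
\sum_{m=0}^{2^k-1}p_{t_i}^D(z_m,z)\gtrsim\eps^{-2}\sum_{j=1}^kd_j(i),\qquad z\in E_i.
\end{equation}

At least half of the indices $i$ satisfy $\sum_jd_j(i)\geq k/2$. The union $E$ of the corresponding cells has $\mu(E)\geq\eps$. Let $f\coloneqq\sum_m\mu(U_m)^{-1}1_{U_m}$, where $U_m$ is a small disc centred at $z_m$. Then $\|f\|_1=\eps^{-1}$. The kernels $p^D_{t_i}$ are continuous and $\overline E$ is a compact subset of $D$. Thus, if the discs are small enough,~\eqref{allscales} gives
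\[
\max_iP_{t_i}^Df\gtrsim k\eps^{-2}\qquad\text{on }E.
\]
Since every $t_i$ is less than $T_0$, we conclude that $\w_{T_0}(D,G)\gtrsim k\eps^{-2}\cdot\eps\cdot\eps=k$.\qed

\section{Weak type $(1,1)$ for finite $N$}\label{sec:N}
In this section, we prove the following theorem. We agree that $\kappa T=0$ if $\kappa=0$.

\begin{theorem}\label{teo:N}
There is an absolute constant $C$ with the following properties. Let $\kappa\geq0$ and $0<T\leq\infty$, with $\kappa T<\infty$.
\begin{itemize}
\item[\emph{(i)}] If $2\leq N<\infty$ and $\Ric_V^N\geq-\kappa$, then $\w_T(M)\leq C\log(N+\kappa T)$.
\item[\emph{(ii)}] For every integer $N\geq3$ there is a complete Riemannian manifold $M$ of dimension $N$, with $V=0$ and $\Ric\geq-\kappa$, such that $\w_T(M)\geq C^{-1}\log(N+\kappa T)$. If $\kappa=0$, one can take for $M$ a smooth convex hypersurface in $\R^{N+1}$.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem~\ref{teo:N}, (i)}
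The main step holds on every weighted manifold. Let $f\in L^1(\mu)\cap L^2(\mu)$ be nonnegative, and set
\[
u(t)\coloneqq P_tf,\qquad v(t)\coloneqq\min(u(t),1),\qquad\Pi_j\coloneqq2^{-j}\int_0^{2^j}P_s\,\dd s\quad(j\in\Z).
\]
Define
\[
g_j(x)^2\coloneqq2^{-j}\int_0^\infty\big|(I-\Pi_j)v(t)(x)\big|^2\,\dd t,\qquad\Ss\coloneqq\Big(\sum_{j\in\Z}g_j^2\Big)^{1/2}.
\]

\begin{lemma}\label{lem:square}
With this notation,
\begin{itemize}
\item[\emph{(1)}] $\|\Ss\|_2^2\leq4\|f\|_1$;
\item[\emph{(2)}] if $a<b$ are integers, $0<t_0\leq2^b$ and $u(t,x)\geq1$ for all $t\in[t_0,t_0+2^a]$, then
\[
1\leq4\,\Ms f(x)+\sqrt{2(b-a)}\;\Ss(x).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Phi(s)\coloneqq\int_0^s\min(s',1)\,\dd s'$, so that $0\leq\Phi(s)\leq s$ for $s\geq0$. Then
\[
\frac{\dd}{\dd t}\int_M\Phi(u(t))\,\dd\mu=-\int_M\nabla u(t)\cdot\nabla v(t)\,\dd\mu=-\|\nabla v(t)\|_2^2,
\]
whence $\int_0^\infty\|\nabla v(t)\|_2^2\,\dd t\leq\|f\|_1$. The spectral multiplier of $I-\Pi_j$ at $\lambda\geq0$ lies between $0$ and $\min(2^j\lambda,1)$, and
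\[
\sum_{j\in\Z}2^{-j}\min(2^j\lambda,1)^2\leq4\lambda.
\]
Thus (1) follows from the spectral theorem.

To prove (2), take independent random variables $\xi,\xi_a,\dots,\xi_{b-1}$, where $\xi$ is uniform on $[0,2^a]$ and $\xi_j$ is uniform on $[0,2^j]$. Put $s_a\coloneqq t_0+\xi$ and $s_{j+1}\coloneqq s_j+\xi_j$. Then $s_j\leq t_0+2^j$, and $s_j$ has a density bounded by $2^{1-j}$. Let $e_j\coloneqq\E\,v(s_j,x)$.

Since $P_s$ is sub-Markovian, $P_sv(t)\leq\min(u(t+s),1)=v(t+s)$. Averaging over $s\in[0,2^j]$, we get $e_{j+1}\geq\E\big[\Pi_jv(s_j)(x)\big]$. By the Cauchy--Schwarz inequality and the bound on the density of $s_j$,
\[
e_j-e_{j+1}\leq\E\,\big|(I-\Pi_j)v(s_j)(x)\big|\leq\sqrt2\,g_j(x).
\]
By assumption $e_a=1$, while
\[
e_b\leq2^{1-b}\int_0^{2^{b+1}}u(t,x)\,\dd t\leq4\,\Ms f(x).
\]
Summing over $a\leq j<b$ and using the Cauchy--Schwarz inequality again, we obtain (2).
\end{proof}

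Assume now that $\Ric_V^N\geq-\kappa$, and let $\Lambda\coloneqq\max(2,CN(1+\kappa T))$ with $C$ as in~\eqref{LYglobal}. Suppose that $u(t_0,x)>e$ for some $t_0<T$. By~\eqref{LYglobal}, $\partial_t\log u(t,x)\geq-\Lambda/t_0$ for $t\geq t_0$. Hence $u(t,x)\geq1$ for $t_0\leq t\leq t_0+t_0/\Lambda$. Choose integers $a$ and $b$ with
\[
2^a\leq t_0/\Lambda<2^{a+1},\qquad2^{b-1}<t_0\leq2^b.
\]
Then $0<b-a\leq J\coloneqq2+\log_2\Lambda$. By Lemma~\ref{lem:square}, (2), either $\Ms f(x)\geq1/8$ or $\Ss(x)^2\geq1/(8J)$. The weak type of $\Ms$ and Lemma~\ref{lem:square}, (1) give
\[
\mu\{\Hs^*_Tf>e\}\lesssim J\,\|f\|_1\lesssim\log(N+\kappa T)\,\|f\|_1.
\]
By homogeneity, this proves (i).\qed

\subsection{Proof of Theorem~\ref{teo:N}, (ii)}
We find a convex hypersurface with $\w_T\gtrsim\log N$ and, when $\kappa T\geq2$, a manifold with $\Ric\geq-\kappa$ and $\w_T\gtrsim\log(\kappa T)$. One of the two then has the required property. Since $\w_T\geq1$ always, a round sphere will do when the parameter in question is bounded by an absolute constant.

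\textbf{1.} \emph{Large $N$.} Let $m\coloneqq(N-2)/2$, and let $k$ be the largest integer with $2^{19k}\leq m$. Take $G$ and $D$ from Proposition~\ref{prop:model}. On $\overline D$ we have $G\lesssim\eps^{-9}$, so the function
\[
G_m\coloneqq-m\log(1-G/m)
\]
is smooth near $\overline D$. Moreover,
\[
\nabla G_m=\frac{\nabla G}{1-G/m},\qquad\Delta G_m=\frac{\Delta G}{1-G/m}+\frac{|\nabla G|^2}{m(1-G/m)^2}.
\]
Therefore $|G_m-G|+|W_{G_m}-W_G|\lesssim\eps^{-18}/m\leq\eps$ on $D$. By Lemma~\ref{lem:compare},
\begin{equation}\label{Gm}
\w_{T_0}(D,G_m)\gtrsim k\approx\log N.
\end{equation}

For $\eta>0$, consider
\[
\Sigma_\eta\coloneqq\big\{(z,\zeta)\in\R^2\times\R^{N-1}\colon\eta^{-2}|\zeta|^2+G(z)/m=1\big\}.
\]
This is a level set of a smooth convex function whose minimum is $0$. It is therefore a smooth, complete, connected convex hypersurface in $\R^{N+1}$, and its sectional curvature is nonnegative. The part of $\Sigma_\eta$ above $D$ is $D\times\mathbb{S}^{N-2}$, with the metric
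\[
g_\eta+\varrho^2g_{\mathbb{S}^{N-2}},\qquad\text{where }\varrho\coloneqq\eta\,(1-G/m)^{1/2},\quad g_\eta\coloneqq\dd z^2+\dd\varrho^2.
\]
Observe that $\varrho^{N-2}$ is a constant multiple of $e^{-G_m}$. Hence, on functions of $z$ alone, the Dirichlet heat semigroup of this part of $\Sigma_\eta$ is that of the weighted manifold $(D,g_\eta,e^{-G_m}\,\dd\vol_{g_\eta})$.

As $\eta\to0$, the metric $g_\eta$ converges to the Euclidean one, smoothly on $\overline D$. The semigroups thus converge strongly in $L^2(D)$, at each time, to the Dirichlet semigroup of $G_m$. Since weak type constants can be tested on finite sets of times, Fatou's lemma gives
\[
\liminf_{\eta\to0}\w_{T_0}(\Sigma_\eta)\geq\w_{T_0}(D,G_m).
\]
By~\eqref{Gm}, $\w_{T_0}(\Sigma_\eta)\gtrsim\log N$ for small $\eta$. A dilation replaces $T_0$ with any $T$.

\textbf{2.} \emph{Large $\kappa T$.} By scaling, we may assume that $\kappa=1$. Let $k$ be the largest integer with $2^{10k}T_0\leq T$. Set $\ell\coloneqq\eps^{-5}$ and $F\coloneqq G(\cdot/\ell)$. Then $F$ is convex and $|\nabla F|\leq1$. Endow $M\coloneqq\R^2\times\mathbb{S}^1$ with the complete metric $\dd z^2+e^{-2F}\dd\phi^2$. Its Ricci tensor is $\nabla^2F-\dd F\otimes\dd F$ on the base and $\Delta F-|\nabla F|^2$ on the fibre, with no mixed terms. Hence $\Ric\geq-1$. On functions of $z$, the heat semigroup of $M$ is that of the potential $F$, so that
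\[
\w_T(M)\geq\w_{\ell^2T_0}(\ell D,F)=\w_{T_0}(D,G)\gtrsim k\approx\log T.
\]
For $N>3$, take the product with a flat torus.\qed

\section{Failure of the weak type $(1,1)$ for $N=\infty$}\label{sec:generic}
For $\kappa\in\R$, let
\[
\Vs_\kappa\coloneqq\{V\in C^\infty(\R^n;\R)\colon\nabla^2V\geq\kappa I\}
\]
be the set of potentials on $\R^n$ with $\Ric_V\geq\kappa$. It is closed in the Fr\'echet space $C^\infty(\R^n;\R)$, so it is a Baire space. The Gauss measure corresponds to a point of $\Vs_2$, and the inverse Gauss measure to a point of $\Vs_{-2}$.

\begin{theorem}\label{teo:generic}
Let $n\geq2$ and $\kappa\in\R$. The set of all $V\in\Vs_\kappa$ such that
\[
\w_T(\R^n,V)=\infty\qquad\text{for every }T>0
\]
is a dense $G_\delta$ subset of $\Vs_\kappa$.
\end{theorem}

\begin{proof}
This set is the intersection of the sets
\[
\mathcal{O}_j\coloneqq\{V\in\Vs_\kappa\colon\w_{1/j}(\R^n,V)>j\},\qquad j\geq1.
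\]
If $V\in\mathcal{O}_j$, then $\w_{1/j}(U,V)>j$ for some ball $U$. By Lemma~\ref{lem:compare}, this inequality persists under perturbations which are small in $C^2(\overline U)$. So $\mathcal{O}_j$ is open.

To prove that $\mathcal{O}_j$ is dense, fix $V_0\in\Vs_\kappa$ and a compact set $K\subset\R^n$. It suffices to find $V\in\mathcal{O}_j$ which equals $V_0$ on $K$. Write the points of $\R^n$ as $(z,\zeta)\in\R^2\times\R^{n-2}$, and let $Q\coloneqq(-1,1)^{n-2}$. If $n=2$, the variable $\zeta$ and the factor $Q$ are absent. Take $G$ and $D$ from Proposition~\ref{prop:model}, and regard $G$ as a function on $\R^n$. For $t<T_0$, the Dirichlet heat semigroup of $Q$ maps $1$ to a function which is at least $c_n>0$ on $\frac12Q$. Testing on functions $f\otimes1_Q$, we get
\[
\w_{T_0}(D\times Q,G)\geq c_n'\,k.
\]
Fix $k$ so large that $c_n'k>e^4j$.

Choose $z_0\in\R^2$ such that the open cone $z_0+\{x<0,\ \eps x<y<0\}$ contains the projection of $K$ onto $\R^2$. For $\ell>0$, let
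\[
V(z,\zeta)\coloneqq V_0(z,\zeta)+G\Big(\frac{z-z_0}{\ell}\Big).
\]
Since $G$ is convex, $V\in\Vs_\kappa$. By Proposition~\ref{prop:model}, (2), the second term vanishes on
\[
z_0+\{x\leq0,\ \ell(R-10\eps)+\eps x\leq y\leq\ell(R-\eps)\}.
\]
Hence $V=V_0$ on $K$ if $\ell$ is small. Moreover,
\[
V(z_0+\ell z,\ell\zeta)-V_0(z_0,0)\longrightarrow G(z)\qquad\text{in }C^2\big(\overline{D\times Q}\big)\text{ as }\ell\to0.
\]
By scaling and Lemma~\ref{lem:compare} with $\eta=1$, we have $\w_{\ell^2T_0}(\R^n,V)\geq e^{-4}c_n'k>j$ for small $\ell$. If also $\ell^2T_0\leq1/j$, then $V\in\mathcal{O}_j$. Baire's theorem completes the proof.
\end{proof}

On a manifold, $P_tf\to f$ almost everywhere for $f\in L^1(\mu)$, by local regularity. In infinite dimensions Theorem~\ref{teo:generic} turns into a divergence statement, by the usual independence argument.

\begin{corollary}\label{cor:product}
There is a smooth $V$ on $\R^2$, with $\nabla^2V\geq I$ and $\mu(\R^2)=1$, for which the following holds. If $\mathbf{P}_t$ is the product semigroup on $\big((\R^2)^{\N},\mu^{\otimes\N}\big)$, there is an integrable function $F\geq0$ such that
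\[
\limsup_{t\to0,\ t\in\mathbb{Q}}\mathbf{P}_tF=\infty\qquad\text{almost everywhere.}
\]
\end{corollary}
\begin{proof}
Take $V\in\Vs_1$ as in Theorem~\ref{teo:generic}, and add a constant to normalise $\mu$. For each $j\geq1$ there is $f_j\geq0$ such that the set $E_j\coloneqq\{\Hs^*_{1/j}f_j>j\}$ satisfies $\mu(E_j)\geq2^j\|f_j\|_1>0$. By continuity in $t$, rational times suffice in the definition of $E_j$. Choose disjoint sets $I_j\subset\N$ with $\lceil1/\mu(E_j)\rceil$ elements, and put
\[
F(z_1,z_2,\dots)\coloneqq\sum_{j\geq1}\sum_{i\in I_j}f_j(z_i).
\]
Then $\|F\|_1\leq\sum_j2^{1-j}<\infty$. The events $\{z_i\in E_j\text{ for some }i\in I_j\}$ are independent, and each has probability at least $1-e^{-1}$. Almost surely, infinitely many of them occur. On the $j$-th of them, $\mathbf{P}_tF>j$ for some rational $t<1/j$.
\end{proof}

\section{Weak type $(1,1)$ and admissible balls}\label{sec:Hardy}
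The model potential has a very large Hessian at points where its gradient is small. We now show that the weak type $(1,1)$ holds when this is ruled out. In Theorem~\ref{teo:Hardy}, the balls $B(x,r)$ with $r\lesssim\rho(x)$ play the role of the admissible balls of~\cite{Bruno}, which correspond to $\rho(x)\approx(1+|x|)^{-1}$. From now on, constants may depend on all the data, but not on $f$.

\begin{theorem}\label{teo:Hardy}
Suppose that there are a bounded Lipschitz function $\rho>0$ and a bounded function $q\geq0$ on $M$, a finite $N$, and constants $c_0,C_0>0$, such that $\Ric_V^N\geq-C_0\rho^{-2}$ and
\begin{equation}\label{Hardy}
\int_M\frac{c_0+|\nabla\rho|^2}{\rho^2}\,\psi^2\,\dd\mu\leq\int_M\big(|\nabla\psi|^2+q\psi^2\big)\,\dd\mu\qquad\text{for all real }\psi\in C_c^\infty(M).
\end{equation}
Then
\begin{itemize}
\item[\emph{(i)}] $\Hs^*_T$ is of weak type $(1,1)$ for every $T<\infty$;
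\item[\emph{(ii)}] if $q$ has compact support, $\Hs^*$ is of weak type $(1,1)$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:Hessian}
Suppose that $\Ric\geq-C(1+|\nabla V|^2)$ for some $C>0$.
\begin{itemize}
\item[\emph{(i)}] If $\|\nabla^2V\|\leq\frac1{4n}|\nabla V|^2+C$, then $\Hs^*_T$ is of weak type $(1,1)$ for every $T<\infty$.
\item[\emph{(ii)}] If $|\nabla V|\geq b>0$ and $\|\nabla^2V\|\leq\frac1{4n}|\nabla V|^2$ outside a compact set, then $\Hs^*$ is of weak type $(1,1)$.
\end{itemize}
\end{corollary}

\subsection{A weighted Green operator}
We may enlarge $q$. Thus we take it constant in case (i), and smooth with compact support in case (ii). Let
\[
\widetilde P_t\coloneqq e^{-t(\Ls+q)},\qquad\Gs F\coloneqq\int_0^\infty\widetilde P_tF\,\dd t\quad(F\geq0).
\]

\begin{lemma}\label{lem:Green}
If~\eqref{Hardy} holds, then $\mu\{\rho^{-2}\Gs F>\alpha\}\leq\|F\|_1/(c_0\alpha)$ for all $F\geq0$ and $\alpha>0$.
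\end{lemma}
\begin{proof}
By homogeneity and monotone convergence, we may take $\alpha=1$ and $F$ bounded, and replace $\Gs F$ with the solution $v\in W_0^{1,2}(U)$ of $(\Ls+q)v=F$ in a relatively compact open set $U$. This solution exists by~\eqref{Hardy}, and it is nonnegative. As $\rho$ is bounded away from $0$ on $U$, the function $\varphi\coloneqq\min(\rho^{-2}v,1)$ belongs to $W_0^{1,2}(U)$.

Where $\varphi<1$ we have $v=\rho^2\varphi$, and almost everywhere else $\nabla\varphi=0$. Consequently,
\[
\nabla v\cdot\nabla\varphi=\nabla(\rho^2\varphi)\cdot\nabla\varphi=|\nabla(\rho\varphi)|^2-\varphi^2|\nabla\rho|^2\qquad\text{almost everywhere.}
\]
Also $v\varphi\geq(\rho\varphi)^2$. We test the equation with $\varphi$ and apply~\eqref{Hardy} to $\rho\varphi$, which is allowed by density. This gives
\[
\|F\|_1\geq\int_U\Big(|\nabla(\rho\varphi)|^2+q(\rho\varphi)^2-\varphi^2|\nabla\rho|^2\Big)\,\dd\mu\geq c_0\int_U\varphi^2\,\dd\mu\geq c_0\,\mu\{v\geq\rho^2\}.\qedhere
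\]
\end{proof}

\subsection{Proof of Theorem~\ref{teo:Hardy}}
Let $f\geq0$ be bounded, nonzero and compactly supported, and let $u(t)\coloneqq P_tf$. Since $\rho$ is Lipschitz, $\rho\geq\rho(x)/2$ on a ball $B(x,c\rho(x))$. By~\eqref{LYlocal},
\[
\partial_t\log u(t,x)\gtrsim-\big(t^{-1}+\rho(x)^{-2}\big).
\]
Hence $u(t,x)\lesssim u(s,x)$ whenever $t\leq s\leq t+\min(t,\rho(x)^2)$. Averaging over these $s$, we obtain
\begin{equation}\label{window}
u(t,x)\lesssim\Ms f(x)+\rho(x)^{-2}\int_t^{t+\rho(x)^2}u(s,x)\,\dd s\qquad\text{for all }t>0.
\end{equation}

(i) Here $q$ is constant, so $P_s=e^{qs}\widetilde P_s$. For $t<T$, the integral in~\eqref{window} is at most $e^{q(T+\|\rho\|_\infty^2)}\,\Gs f(x)$. Thus $\Hs^*_Tf\lesssim\Ms f+\rho^{-2}\Gs f$, and Lemma~\ref{lem:Green} applies.

(ii) Let $K$ be a closed ball containing the support of $q$. By the parabolic Harnack inequality on compact sets,
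\[
\sup_Ku(r)\lesssim\inf_Ku(r+1)\leq\mu(K)^{-1}\|f\|_1\qquad\text{uniformly for }r\geq1.
\]
Duhamel's formula then gives
\begin{align*}
u(s)&=\widetilde P_sf+\int_0^s\widetilde P_{s-r}\big(qu(r)\big)\,\dd r\\
&\leq\widetilde P_sf+\int_0^{\min(s,1)}\widetilde P_{s-r}\big(qu(r)\big)\,\dd r+C\|f\|_1\,\Gs q.
\end{align*}
We integrate this over $t<s<t+\rho(x)^2$. In the first two terms we extend the integration to all $s>0$. It follows that the integral in~\eqref{window} is at most $\Gs F(x)$, where
\[
F\coloneqq f+q\int_0^1u(r)\,\dd r+C\|\rho\|_\infty^2\|f\|_1\,q.
\]
The function $F$ does not depend on $t$, and $\|F\|_1\lesssim\|f\|_1$. Thus $\Hs^*f\lesssim\Ms f+\rho^{-2}\Gs F$, and Lemma~\ref{lem:Green} concludes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:Hessian}}
Let $\rho\coloneqq(a^2+|\nabla V|^2)^{-1/2}$, where $a^2=4nC$ in case (i) and $a=b/4$ in case (ii). Then $\rho$ is bounded and $|\nabla\rho|\leq\rho^2\|\nabla^2V\|$. The inequality $\|\nabla^2V\|\leq\rho^{-2}/(4n)$ holds everywhere in case (i), and outside a compact set in case (ii). Wherever it holds,
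\[
|\nabla\rho|^2\leq\frac1{16},\qquad W_V\geq\frac{\rho^{-2}-a^2}4-\frac{\rho^{-2}}8=\frac{\rho^{-2}}8-\frac{a^2}4.
\]
In both cases, therefore, $\rho$ is Lipschitz and $\Ric_V^{n+1}\gtrsim-\rho^{-2}$.

In case (i),~\eqref{groundstate} yields~\eqref{Hardy} with $c_0=1/16$ and $q=a^2/4$. In case (ii), we have $\rho^{-2}\geq17a^2$ outside the compact set, so that $W_V\geq\frac3{32}\rho^{-2}$ there. Hence~\eqref{Hardy} holds with $c_0=1/32$ and $q$ a large multiple of the indicator function of that set. Theorem~\ref{teo:Hardy} now applies.\qed

\begin{remark}\label{rem:examples}
The full maximal operator $\Hs^*$ is thus of weak type $(1,1)$ in the following cases.
\begin{itemize}
\item[(1)] On $\R^n$, when $\kappa I\leq\nabla^2V\leq\kappa'I$ or $\kappa I\leq-\nabla^2V\leq\kappa'I$ with $\kappa>0$. The same is true when $V$ is a nondegenerate quadratic form, a nonconstant linear function, or $\pm(1+|x|^2)^{s/2}$ with $s\geq1$. All these satisfy Corollary~\ref{cor:Hessian}, (ii). They include the cases of~\cite{Sjogren} and~\cite{Salogni}.
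\item[(2)] On every manifold with Ricci curvature bounded from below and a spectral gap, in particular in the setting of~\cite{MMV}. Take $\rho=1$ and $q=0$ in Theorem~\ref{teo:Hardy}.
\item[(3)] On $\R^n\times\mathbb{S}^1$, with the metric $\dd x^2+e^{2|x|^2}\dd\phi^2$ and its Riemannian measure. The operator $2\As$ is the restriction of the Laplace--Beltrami operator of this manifold to functions of $x$. The Ricci curvature is unbounded from below, but it is at least $-(2n+4|x|^2)$. By~\eqref{groundstate}, applied in the variable $x$ with potential $-|x|^2$, we have $\int(n+|x|^2)\psi^2\,\dd\vol\leq\int|\nabla\psi|^2\,\dd\vol$. Hence~\eqref{Hardy} holds with $\rho=(4+|x|^2)^{-1/2}$, $c_0=1/8$ and $q=0$.
\end{itemize}
\end{remark}

\begin{remark}
The restriction $T<\infty$ in Corollary~\ref{cor:Hessian}, (i) cannot be removed. For each $k\geq k_0$, take $G$ and $D$ from Proposition~\ref{prop:model}, and let $\ell=\eps^{-5}$. Multiply $G(\cdot/\ell)$ by a standard cut-off function equal to $1$ on $\ell D$ and supported in $2\ell D$. By Proposition~\ref{prop:model}, (1), the gradient and the Hessian of the product are bounded uniformly in $k$. Translate these functions so that their supports are far apart, and let $V$ be their sum. Then $\nabla V$ and $\nabla^2V$ are bounded on $\R^2$, but $\w_\infty(\R^2,V)\geq ck$ for every $k\geq k_0$.
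\end{remark}

\end{document}
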